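\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide,mathrsfs,enumitem,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Prescribing the compact-by-approximable algebra]{Prescribing the quotient algebra of\\ compact by approximable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathscr R$ be a separable, radical Banach algebra of one of two kinds: (i)~an algebra whose left multiplication operators are compact; (ii)~a closed algebra of compact operators on a reflexive Banach space. We construct a separable Banach space~$X$ such that the quotient algebra $\mathscr K(X)/\mathscr A(X)$ of compact by approximable operators is isomorphic to~$\mathscr R$. This leads to two complete descriptions:
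\begin{itemize}
\item a finite-dimensional algebra has the form $\mathscr K(X)/\mathscr A(X)$ if and only if it is nilpotent;
\item a separable, commutative Banach algebra in which the products span a dense subspace has this form if and only if it is radical and has compact multiplication.
\end{itemize}
In particular, $\mathscr A(X)$ can have any finite codimension in~$\mathscr K(X)$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Enflo's solution of the approximation problem~\cite{E} showed that a compact operator need not be \emph{approximable}, that is, a norm limit of finite-rank operators. A Banach space~$X$ therefore carries three possibly distinct small ideals $\mathscr A(X)\subseteq\mathscr K(X)\subseteq\mathscr S(X)$, consisting of the approximable, the compact and the strictly singular operators. The two successive quotients are radical Banach algebras, and the basic question about either of them is which algebras occur.

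A good deal is known about the upper quotient $\mathscr S(X)/\mathscr K(X)$. Laustsen and Wirzenius~\cite{LW} have determined its index of nilpotency when~$X$ is a finite direct sum of Baernstein, Schreier and $\ell_p$-spaces, and Tarbard~\cite{T}, building on the work of Argyros and Haydon~\cite{AH}, has shown that it can have any finite dimension. Large families of algebras have also been realized as Calkin algebras; see for instance \cite{M,LS}.

The lower quotient
\[ \mathfrak A_X=\mathscr K(X)/\mathscr A(X) \]
has been much harder to reach. It vanishes when~$X$ has the approximation property, as the spaces in \cite{AH,LW,M,T} do. Alexander~\cite{A} and Bachelis~\cite{Ba} found subspaces of~$\ell_p$ for which it is non-zero and infinite-dimensional, respectively. Its systematic study was begun by Tylli and Wirzenius \cite{TW1,TW2}, in response to questions of Dales about its size and structure. They produced spaces for which~$\mathfrak A_X$ contains~$c_0$, is non-separable, or has uncountably many closed ideals. These results say that~$\mathfrak A_X$ can be large. To our knowledge, it has not been identified for any space on which it is non-zero, and it has remained open whether it can be non-zero and finite-dimensional.

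We show that $\mathfrak A_X$ can be prescribed within a wide class of radical algebras. Below, $\tau$ denotes the topology of uniform convergence on compact sets, and the scalars are complex.

\begin{theorem}\label{Thm:main}
Let $\mathscr R$ be a separable, radical Banach algebra which satisfies one of the following conditions:
\begin{enumerate}
\item\label{main1} the map $b\mapsto ab$ is a compact operator on~$\mathscr R$ for every $a\in\mathscr R$;
\item\label{main2} $\mathscr R$ is a closed subalgebra of $\mathscr K(M)$ for some reflexive Banach space~$M$;
\item\label{main3} $\mathscr R$ is a relatively $\tau$-closed subalgebra of $\mathscr K(M)$ for some separable Banach space~$M$.
\end{enumerate}
Then there is a separable Banach space~$X$ such that $\mathfrak A_X$ is isomorphic to~$\mathscr R$ as a Banach algebra.
\end{theorem}

Some compactness hypothesis is unavoidable, because Vala's theorem~\cite{V} implies that the maps $x\mapsto axb$ are compact on~$\mathfrak A_X$. For two natural classes of algebras, the necessary and the sufficient conditions meet.

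\begin{corollary}\label{C:iff}
\begin{enumerate}
\item\label{iff1} A finite-dimensional algebra is isomorphic to~$\mathfrak A_X$ for some Banach space~$X$ if and only if it is nilpotent. In that case $X$ can be chosen separable and reflexive.
\item\label{iff2} Let $\mathscr R$ be a separable, commutative Banach algebra in which the products span a dense subspace. Then $\mathscr R$ is isomorphic to~$\mathfrak A_X$ for some Banach space~$X$ if and only if it is radical and all its multiplication operators are compact.
\end{enumerate}
\end{corollary}

We deduce Theorem~\ref{Thm:main} from a result which converts an arbitrary sequence of renormings into an algebra of the form~$\mathfrak A_X$.

\begin{theorem}\label{Thm:norms}
Let $M$ be a Banach space. For each $k\in\N$, let $d_k\in\N$, and let $M_k$ be the space~$M^{d_k}$ with an equivalent norm. For an operator~$A$ on~$M$, write $A^{(k)}$ for the operator $A\oplus\cdots\oplus A$ on~$M_k$ and $\norm A_k$ for its norm. Then there is a Banach space~$X$ such that $\mathfrak A_X$ is isomorphic to the Banach algebra
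\begin{equation}\label{Eq:D}
\mathscr D=\Bigl\{A\in\mathscr K(M):\lim_{k\to\infty}\norm A_k=0\Bigr\},\qquad \norm A_{\mathscr D}=\sup_{k\in\N}\norm A_k.
\end{equation}
The space $X$ is separable if $M$ is separable, and reflexive if $M$ is finite-dimensional.
\end{theorem}

\begin{remark}\label{R:examples}
\begin{enumerate}
\item\label{ex1} For every $n\in\N$, there is a reflexive space~$X$ such that $\mathfrak A_X$ has dimension~$n$ and is nilpotent of index~$n+1$. Thus all products of $n+1$ compact operators on~$X$ are approximable, while some product of~$n$ is not, in analogy with the theorem of~\cite{LW}. The algebra $\mathscr K(X)$ has exactly $n+2$ closed ideals.
\item\label{ex2} Every Banach space, separable or not, is isomorphic to~$\mathfrak A_X$ for some~$X$ when it is given the zero product.
\item\label{ex3} The Volterra convolution algebra $L_1[0,1]$ has the form~$\mathfrak A_X$. So does the weighted convolution algebra $\ell_1(\N,e^{-n^2})$, which is an integral domain.
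\item We do not obtain a description of all the algebras~$\mathfrak A_X$. In particular, we do not know whether each separable one is isomorphic to an algebra as in Theorem~\ref{Thm:main}\ref{main3}.
\end{enumerate}
The first three statements are verified in Remark~\ref{R:justification}.
\end{remark}

The proof draws on several older ideas. We detect non-approximable operators by a convergent sequence of normalized traces, as Enflo~\cite E and Davie~\cite D did. The space is formed by attaching $L_1$-spaces along Hilbertian subspaces, a method of Kisliakov and Pisier (see \cite{P1} and \cite[Chapters~6 and~10]{P2}); our subspaces come from Kashin's random splittings~\cite K. Encoding an algebra by distinguished subspaces is a classical device in algebra~\cite{Br}. The new analytic ingredient is Proposition~\ref{P:random}, which makes attachments of different kinds independent of each other and thereby gives control of \emph{every} compact operator on~$X$. It is an $L_1$-analogue of the robust testability of tensor products of random codes \cite{DHLV,KP}, although we use no results from coding theory.

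\section{Preliminaries}\label{S:2}

\noindent
The scalar field is~$\C$, except in Section~\ref{S:3}. Operators are bounded and linear, and $\mathscr B(X,Y)$ is the space of operators from~$X$ to~$Y$. The notation $a\lesssim b$ means that $a\le Cb$ for an \emph{absolute} constant~$C$.

We write $\pi_2(T)$ for the $2$-summing norm of an operator~$T$. Besides the ideal property, we need two facts: the identity on~$\ell_2^n$ has $2$-summing norm~$\sqrt n$, and a $2$-summing operator defined on a subspace extends to the whole space with the same $2$-summing norm \cite[Chapter~4]{DJT}. We also use the following results about compact operators.
\begin{enumerate}[label={\normalfont(K\arabic*)}]
\item\label{K1} If $S$ and $T$ are compact, then the map $U\mapsto SUT$ is compact~\cite V.
\item\label{K2} Every compact operator is the composition of two compact operators~\cite F.
\item\label{K3} Let $\Sigma$ be a relatively norm-compact subset of $\mathscr K(Y)$ such that every finite product of its members is quasinilpotent. Then $\sup\{\norm{T_1\cdots T_m}^{1/m}:T_1,\dots,T_m\in\Sigma\}\to0$ as $m\to\infty$. This is a case of the Berger--Wang formula of Shulman and Turovskii~\cite{ST}.
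\item\label{K4} The $\tau$-continuous functionals on $\mathscr K(M)$ are those of the form $A\mapsto\sum_{i=1}^\infty\xi_i^*(A\xi_i)$, where $\xi_i\in M$, $\xi_i^*\in M^*$ and $\sum_i\norm{\xi_i^*}\,\norm{\xi_i}<\infty$ \cite[Proposition~1.e.3]{LT}. If $M$ is reflexive, then every bounded functional on $\mathscr K(M)$ has this form~\cite{FS}.
\end{enumerate}

An \emph{$\ell_1$-space} is a space $P=\ell_1(I)$ for some set~$I$. For a finite-dimensional normed space~$H$, we give $H\otimes P$ the norm of $\ell_1(I;H)$. A \emph{cover} of a Banach space~$Y$ is a contraction $q\colon P\to Y$, defined on an $\ell_1$-space, such that each $y\in Y$ has a preimage of norm at most~$2\norm y$. Covers always exist. We always choose them with $I$ countable if $Y$ is separable, and with $I$ finite if $Y$ is finite-dimensional.

\begin{lemma}\label{L:lift}
Let $T$ be a compact operator from an $\ell_1$-space to a Banach space~$Y$. Then $T$ is approximable. For every cover~$q$ of~$Y$, there is a compact operator~$\widetilde T$ such that $q\widetilde T=T$ and $\norm{\widetilde T}\lesssim\norm T$.
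\end{lemma}

\begin{proof}
Call an operator on an $\ell_1$-space \emph{simple} if it takes only finitely many values on the unit vector basis. Set $T_0=0$, and choose simple operators $T_n$ with $\norm{T-T_n}\le2^{-n}\norm T$. Each difference $T_n-T_{n-1}$ is simple, so it lifts through~$q$ to a simple operator of at most twice the norm. Let $\widetilde T$ be the sum of these liftings.
\end{proof}

A finite set~$\Omega$ carries the uniform probability measure, to which $\E$, $\norm\cdot_1$ and $\norm\cdot_2$ refer. A function $F$ from~$\Omega$ to a Banach space~$Y$ determines the operator
\[ \widehat F\colon L_2(\Omega)\to Y,\qquad \widehat Ff=\E(fF). \]
If the subspace $B\subseteq L_2(\Omega)$ is closed under complex conjugation, then $F\in B^\perp\otimes Y$ if and only if $\widehat F$ vanishes on~$B$. The next result is proved in Section~\ref{S:3}.

\begin{proposition}\label{P:random}
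Let $(r_t)_{t\in\mathcal T}$ be a countable family of natural numbers. There are finite sets~$\Omega_t$ and mutually orthogonal subspaces $R_t,B_t\subseteq L_2(\Omega_t)$, closed under complex conjugation, such that $\dim R_t=r_t$ and the following statements hold, where $S_t=R_t+B_t$.
\begin{enumerate}
\item\label{random1} $\norm f_2\lesssim\norm f_1$ whenever $f\in S_t$ or $f\in B_t^\perp$.
\item\label{random2} Let $t\ne t'$. Each function $F\in B_t^\perp\otimes\C^{\Omega_{t'}}+\C^{\Omega_t}\otimes S_{t'}$ on $\Omega_t\times\Omega_{t'}$ can be written as $F=F'+F''$, where $F'\in B_t^\perp\otimes\C^{\Omega_{t'}}$, $F''\in\C^{\Omega_t}\otimes S_{t'}$ and $\norm{F'}_1+\norm{F''}_1\lesssim\norm F_1$.
\end{enumerate}
\end{proposition}

We call a Banach space \emph{tame} if it is isometric to an $\ell_2$-sum of subspaces of $L_1$-spaces. Since $\ell_2^n$ embeds isometrically in~$L_1$, every $\ell_2$-sum of spaces of the form $\ell_1(I;\ell_2^n)$ is tame.

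\begin{lemma}\label{L:tame}
Let $F\in B_t^\perp\otimes Y$, with $B_t$ as in Proposition~{\normalfont\ref{P:random}}.
\begin{enumerate}
\item\label{tame1} If $Y$ is a subspace of $L_1(\mu)$, then $\max\{\pi_2(\widehat F),\norm F_{L_2(Y)}\}\lesssim\norm F_{L_1(Y)}$.
\item\label{tame2} If $Y$ is tame, then $\pi_2(\widehat F)\lesssim\norm F_{L_2(Y)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In~\ref{tame1}, the function $F_x\colon\omega\mapsto F(\omega)(x)$ belongs to $B_t^\perp$ for almost every~$x$. By Minkowski's inequality, both quantities on the left are at most $\int\norm{F_x}_2\,d\mu(x)$, and this is $\lesssim\int\norm{F_x}_1\,d\mu(x)=\norm F_{L_1(Y)}$. Part~\ref{tame2} follows by applying~\ref{tame1} in each summand and adding the squares.
\end{proof}

\section{The proof of Proposition~\ref{P:random}}\label{S:3}

\noindent
We work over~$\R$ and complexify at the end. Set $\gamma=10^{-9}$. The property of random subspaces that we require is the following strengthening of Kashin's.

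\begin{definition}
Let $m\in\N$. A subspace $S\subseteq\R^\Omega$ is \emph{$m$-spread} if
\begin{equation}\label{Eq:spread} \sum_{i=1}^r\norm{h_i-f_i}_1\ge\gamma r \end{equation}
whenever $1\le r\le m$, the functions $h_1,\dots,h_r\in S$ are orthonormal, and $f_1,\dots,f_r\in\R^\Omega$ are constant on each set of some common partition of~$\Omega$ into at most $2^r$ sets.
\end{definition}

This property passes to subspaces. Taking $r=1$ and $f_1=0$, we see that it implies $\gamma\norm h_2\le\norm h_1$ for $h\in S$.

\begin{lemma}\label{L:spread}
Fix $m\in\N$. The probability that a uniformly distributed subspace of~$\R^N$ of dimension $d=2N/3$ is $m$-spread tends to~$1$ as $N\to\infty$ through the multiples of~$3$.
\end{lemma}

\begin{proof}
Realize the subspace as the range of an $N\times d$ matrix~$G$ with independent standard Gaussian entries, and write $\lvert\,\cdot\,\rvert$ for the usual Euclidean norm. The extreme singular values of $N^{-1/2}G$ are asymptotically confined to $[1-\sqrt{2/3},1+\sqrt{2/3}]$ by \cite[Theorem~II.13]{DS}. Hence, with probability tending to~$1$,
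\begin{equation}\label{Eq:sv} \lvert a\rvert/10\le\norm{Ga}_2\le2\lvert a\rvert\qquad(a\in\R^d). \end{equation}

Fix $r\le m$, and let $\mathcal M$ be the set of $d\times r$ matrices whose singular values lie in $[1/2,10]$. In the Hilbert--Schmidt norm, $\mathcal M$ contains a $\gamma\sqrt r$-net with at most $(21/\gamma)^{rd}$ elements. There are at most $2^{rN}$ partitions to consider. For each of them, the corresponding tuples $(f_i)$ with $\sum_i\norm{f_i}_1\le2r$ form a ball in a space of dimension at most~$r2^r$, and this ball has a $\gamma r$-net with at most $(5/\gamma)^{r2^r}$ elements.

Suppose that \eqref{Eq:sv} holds and \eqref{Eq:spread} fails, and write $h_i=Ga_i$. The matrix with columns~$a_i$ belongs to~$\mathcal M$, and $\sum_i\norm{f_i}_1\le2r$. Passing to the nets, we find net points $(a_i')$ and $(f_i')$ such that
\begin{equation}\label{Eq:net} \sum_{i=1}^r\norm{Ga_i'-f_i'}_1\le4\gamma r. \end{equation}
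For fixed net points, the matrix with columns $Ga_i'$ has independent Gaussian rows with covariance at least~$I/4$, so its density on $\R^{rN}$ is at most~$1$. Inequality~\eqref{Eq:net} confines it to a ball of radius $4\gamma rN$ in $\ell_1^{rN}$, and such a ball has volume at most $(8e\gamma)^{rN}$. The probability that \eqref{Eq:net} holds for some partition and some net points is therefore at most
\[ (5/\gamma)^{r2^r}\bigl(16e\cdot21^{2/3}\gamma^{1/3}\bigr)^{rN}\le(5/\gamma)^{r2^r}2^{-rN}, \]
which tends to~$0$.
\end{proof}

The following lemma is a form of the theorem of Kisliakov and Pisier on quotients of~$L_1$ by reflexive subspaces \cite[Chapter~6]{P2}. We give a short proof of the case that we need.

\begin{lemma}\label{L:KP}
There is an absolute constant $C_0\ge1$ with the following property. Let $S'\subseteq\R^{\Omega'}$ be $1$-spread, set $Y=L_1(\Omega')/S'$, and let $w\colon\ell_2^r\to Y^*$ be a contraction. Then there is a function $\Psi\colon\{-1,1\}^r\to Y^*$ such that
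\[ \max_\varepsilon\norm{\Psi(\varepsilon)}\le C_0,\qquad\E\Psi=0\qquad\text{and}\qquad\E(\varepsilon_i\Psi)=we_i\quad(1\le i\le r). \]
\end{lemma}

\begin{proof}
Given $z_1,\dots,z_r\in Y$, set $z(\varepsilon)=\sum_i\varepsilon_iz_i$, and let $F(\varepsilon)\in L_1(\Omega')$ be a representative of $z(\varepsilon)$ with the same norm. Let $F_1=\sum_i\varepsilon_if_i$ be the part of degree one in the Walsh expansion of~$F$. Then $f_i$ represents~$z_i$, and $F-F_1$ takes values in~$S'$.

Let $\Delta$ multiply the Walsh functions of degree~$j$ by~$2^{-j}$. This operator is convolution with a probability measure, so it is contractive on $L_2(L_1)$. The operator $\Delta-\frac12I$ annihilates~$F_1$, and $\lvert2^{-j}-\frac12\rvert\ge\frac14$ for $j\ne1$. Consequently
\[ \norm{F-F_1}_{L_2(L_2)}\le4\norm{(\Delta-\tfrac12I)(F-F_1)}_{L_2(L_2)}\le\frac4\gamma\norm{(\Delta-\tfrac12I)F}_{L_2(L_1)}\le\frac6\gamma\norm z_{L_2(Y)}. \]
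Kahane's inequality now gives $\norm{F_1}_{L_1(L_1)}\lesssim\norm z_{L_1(Y)}$. Since $Y^*\subseteq L_\infty(\Omega')$, we have $\sum_i(we_i)^2\le1$ pointwise, so Khintchine's inequality yields
\[ \Bigl\lvert\sum_i\langle we_i,z_i\rangle\Bigr\rvert\le\Bigl\lVert\Bigl(\sum_if_i^2\Bigr)^{1/2}\Bigr\rVert_1\lesssim\norm{F_1}_{L_1(L_1)}\lesssim\norm z_{L_1(Y)}. \]
Extend the functional $z\mapsto\sum_i\langle we_i,z_i\rangle$ to $L_1(\{-1,1\}^r;Y)$ by the Hahn--Banach theorem, and let $\Psi$ be the odd part of the function which represents the extension.
\end{proof}

We can now prove the central estimate. Its point is that the constant does not depend on~$m$.

\begin{lemma}\label{L:split}
Let $S\subseteq\R^\Omega$ be $m$-spread and $S'\subseteq\R^{\Omega'}$ be $1$-spread, where $\lvert\Omega'\rvert\le m$. Then each $F\in S\otimes\R^{\Omega'}+\R^\Omega\otimes S'$ is a sum $F'+F''$, where $F'\in S\otimes\R^{\Omega'}$, $F''\in\R^\Omega\otimes S'$ and $\norm{F'}_1+\norm{F''}_1\lesssim\norm F_1$.
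\end{lemma}

\begin{proof}
Set $Y=L_1(\Omega')/S'$, and let $\Phi(\omega)\in Y$ be the class of $F(\omega,\cdot\,)$. We may suppose that $\Phi\ne0$. We have $\Phi\in H\otimes Y$ for a subspace $H\subseteq S$ of dimension $r\le m$. Give $H$ the $L_2$-norm, and let $\nu$ be the projective tensor norm of $\Phi$ in $H\otimes Y$. It suffices to show that
\begin{equation}\label{Eq:nu} \nu\lesssim\norm\Phi_{L_1(Y)}. \end{equation}
Indeed, take a representation of~$\Phi$ which attains~$\nu$, and replace each vector from~$Y$ in it by a representative of the same norm. This produces $F'\in S\otimes\R^{\Omega'}$ with $F-F'\in\R^\Omega\otimes S'$ and $\norm{F'}_1\le\nu\lesssim\norm F_1$.

By duality, there is a contraction $w\colon H\to Y^*$ such that the bilinear form $(g,h)\mapsto\langle wg,\widehat\Phi h\rangle$ on~$H$ has trace~$\nu$. Its singular value decomposition provides orthonormal bases $(e_i)$ and $(h_i)$ of~$H$ such that, with $z_i=\widehat\Phi h_i$,
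\[ \Phi=\sum_{i=1}^rh_i\otimes z_i,\qquad\langle we_i,z_j\rangle=\sigma_i\delta_{ij},\qquad\sigma_1\ge\dots\ge\sigma_r\ge0,\qquad\sum_{i=1}^r\sigma_i\ge\nu. \]

We first find bounded martingale differences which correlate with the functions~$h_i$. Let $\mathcal F_0$ be the trivial algebra on~$\Omega$. Recursively, set $g_i=h_i-\E(h_i\mid\mathcal F_{i-1})$, choose $\zeta_i\colon\Omega\to\{-1,1\}$ with $\zeta_ig_i=\lvert g_i\rvert$, let $\mathcal F_i$ be generated by $\zeta_1,\dots,\zeta_i$, and define
\[ \varphi_i=\tfrac12\bigl(\zeta_i-\E(\zeta_i\mid\mathcal F_{i-1})\bigr). \]
Then $\lvert\varphi_i\rvert\le1$ and $\E(\varphi_ih_i)=\frac12\norm{g_i}_1$. Since $\mathcal F_s$ has at most $2^s$ atoms, \eqref{Eq:spread} gives $\sum_{i\le s}\norm{g_i}_1\ge\gamma s$ for every $s\le r$. Summation by parts now shows that
\begin{equation}\label{Eq:corr} \sum_{i=1}^r\sigma_i\E(\varphi_ih_i)\ge\frac\gamma2\sum_{i=1}^r\sigma_i\ge\frac{\gamma\nu}2. \end{equation}

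Write $\varphi=(\varphi_1,\dots,\varphi_r)$, and extend each function~$\psi$ on $\{-1,1\}^r$ to $[-1,1]^r$ so that it is affine in each variable. Then
\[ \psi(\varphi(\omega))=\E_\varepsilon\Bigl(\psi(\varepsilon)\prod_{i=1}^r\bigl(1+\varepsilon_i\varphi_i(\omega)\bigr)\Bigr). \]
This Riesz product is non-negative and has mean~$1$ in~$\varepsilon$. It also has mean~$1$ in~$\omega$, by the martingale property. Hence Jensen's inequality gives $\norm{\psi\circ\varphi}_2\le\norm\psi_2$ for scalar-valued~$\psi$.

Take $\Psi$ from Lemma~\ref{L:KP}, set $\lambda=\gamma/(4C_0)$, and write
\[ \Psi(\lambda\varphi(\omega))=\lambda\sum_{i=1}^r\varphi_i(\omega)we_i+\rho(\omega). \]
The left-hand side has norm at most~$C_0$. For $z\in Y$, we have $\langle\rho,z\rangle=\psi\circ\varphi$, where $\psi$ is obtained from $\langle\Psi,z\rangle$ by discarding the Walsh terms of degree less than~$2$ and multiplying those of degree $j\ge2$ by~$\lambda^j$. Thus $\norm{\langle\rho,z\rangle}_2\le\lambda^2C_0\norm z$, and so $\lvert\E\langle\rho,\Phi\rangle\rvert\le\lambda^2C_0\nu$ by the definition of~$\nu$. Combining this with~\eqref{Eq:corr}, we obtain
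\[ C_0\norm\Phi_{L_1(Y)}\ge\E\langle\Psi(\lambda\varphi),\Phi\rangle\ge\Bigl(\frac{\lambda\gamma}2-\lambda^2C_0\Bigr)\nu=\frac{\gamma^2\nu}{16C_0}, \]
which proves~\eqref{Eq:nu}.
\end{proof}

\begin{proof}[Proof of Proposition~{\normalfont\ref{P:random}}]
Enumerate $\mathcal T$ and proceed recursively. At the index~$t$, choose $m\in\N$ which bounds the cardinalities of all the earlier sets. Split $\R^N$ at random into three mutually orthogonal subspaces $B$, $B'$ and~$B''$ of dimension $N/3\ge r_t$. By Lemma~\ref{L:spread}, if $N$ is large enough, then there is a splitting for which both $B+B'$ and $B^\perp=B'+B''$ are $m$-spread. Set $\Omega_t=\{1,\dots,N\}$ and $B_t=B$, and let $R_t$ be a subspace of~$B'$ of dimension~$r_t$.

Then $S_t$ and $B_t^\perp$ are $m$-spread, so \ref{random1} holds. To obtain~\ref{random2}, apply Lemma~\ref{L:split}, taking for~$S$ whichever of $B_t^\perp$ and $S_{t'}$ was chosen later, and for~$S'$ the other one. Both statements pass to the complexifications by taking real and imaginary parts.
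\end{proof}

\section{The proof of Theorem~\ref{Thm:norms}}\label{S:4}

\noindent
The space~$X$ is built in levels. At level~$k$, we take many copies of a cover of~$M_k$ and attach two families of $L_1$-spaces. The first family forces an operator on~$X$ to act in the same way on all the copies, up to a $2$-summing error. The second forces its actions at the levels $k$ and $k+1$ to agree. In the limit we obtain an operator on~$M$, which turns out to be the only obstruction to approximability.

Repeating the spaces $M_k$ does not change~$\mathscr D$, so we may suppose that $M_k=M_{k+1}$ for odd~$k$. Choose covers $q_k\colon P_k\to M_k$, with $q_k=q_{k+1}$ for odd~$k$. Let $J_i\colon M\to M_k$ and $Q_i\colon M_k\to M$ be the coordinate embeddings and projections; the value of~$k$ will be clear from the context. Take an increasing sequence $(D_k)$ in $[1,\infty)$ such that $D_k$ bounds $d_l$ and the norms of all these maps for~$M_l$ whenever $l\le k+1$. Set $n_0=1$, and choose powers $n_k$ of~$2$ so large that
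\begin{equation}\label{Eq:nk} \delta_k:=D_k^9n_k^{-1/2}\le2^{-k}n_{k-1}^{-1/2}\qquad(k\in\N). \end{equation}
Note that $\delta_{k+1}\le\delta_k/2$. Regard $H_k=\ell_2^{n_k}$ as a subspace of~$H_{k+1}$, and define
\[ V_k=H_k\otimes P_k\qquad\text{and}\qquad V=\Bigl(\bigoplus_{k\in\N}V_k\Bigr)_{\ell_2}. \]
We write $[h,p]_k$ for the element $h\otimes p$ of~$V_k$, and $\Pi_k$ for the projection of~$V$ onto~$V_k$.

Let $\mathcal U_k$ consist of the operators $\pm U_1\otimes\dots\otimes U_{\log_2n_k}$ on~$H_k$, where each factor is the $2\times2$ identity matrix or one of the three Pauli matrices. These operators are self-adjoint unitaries, and they satisfy the standard identity
\begin{equation}\label{Eq:Pauli} \E_{U\in\mathcal U_k}\,UTU=\frac{\operatorname{tr}T}{n_k}I_{H_k}\qquad(T\in\mathscr B(H_k)). \end{equation}
Set $E_U=(I_{H_k}+U)/2$, which is an orthogonal projection. Let $\Theta_k\subseteq\mathscr B(M_k,M_{k+1})$ consist of the operators $J_1Q_i$ for $1\le i\le d_k$, together with the identity operator when $k$ is odd. We use the disjoint unions $\mathcal T_k=\mathcal U_k\sqcup\Theta_k$ and $\mathcal T=\bigsqcup_k\mathcal T_k$ as index sets. For each $t\in\mathcal T_k$, we define an $\ell_1$-space~$P_t$ and an operator $u_t\colon H_k\otimes P_t\to V$ as follows.
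\begin{itemize}
\item For $t=U\in\mathcal U_k$, set $P_t=P_k$ and $u_t(h\otimes p)=[E_Uh,p]_k$.
\item For $t=\theta\in\Theta_k$, choose a cover $(\partial_t,\partial_t')\colon P_t\to\Gamma_t$ of the Banach space
\[ \Gamma_t=\{(p,p')\in P_k\oplus_\infty P_{k+1}:\theta q_kp=q_{k+1}p'\}, \]
and set $u_t(h\otimes y)=[h,\partial_ty]_k+[h,\partial_t'y]_{k+1}$.
\end{itemize}

Apply Proposition~\ref{P:random} with $r_t=n_k$ for $t\in\mathcal T_k$, and identify $(R_t,\norm\cdot_2)$ with~$H_k$. Let $W_t=L_1(\Omega_t)\otimes P_t$, and let $N_t=S_t\otimes P_t$, regarded as a closed subspace of~$W_t$. We extend $u_t$ to~$N_t$ by letting it vanish on $B_t\otimes P_t$; then $\norm{u_t}\lesssim1$ by Proposition~\ref{P:random}\ref{random1}. Define
\[ W=\biggl(\bigoplus_{k\in\N}\Bigl(\bigoplus_{t\in\mathcal T_k}W_t\Bigr)_{\ell_1}\biggr)_{\ell_2}, \]
and let $N\subseteq W$ be the closed span of the spaces~$N_t$. Both $V$ and~$W$ are tame. We say that $V_k$, and $W_t$ for $t\in\mathcal T_k$, are the summands of \emph{level}~$k$. Since $u_t$ has range in $V_k\oplus V_{k+1}$ for $t\in\mathcal T_k$, these maps combine to an operator $u\colon N\to V$ with $\norm u\lesssim1$.

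\begin{definition}
Let $X=(V\oplus_1W)/\{(us,-s):s\in N\}$, with quotient map $\varpi\colon V\oplus_1W\to X$.
\end{definition}

We have $\norm{\varpi(v,0)}\le\norm v\lesssim\norm{\varpi(v,0)}$, and we identify $v\in V$ with $\varpi(v,0)$. Writing $jw=\varpi(0,w)$ for $w\in W$, we have $j|_N=u$, and
\begin{equation}\label{Eq:relation} v+jw=0\quad\iff\quad w\in N\ \text{ and }\ v=-uw. \end{equation}
For $K\in\mathscr B(X)$, let $\kappa_k=\kappa_k(K)$ be the norm of the restriction of $K\varpi$ to the closed span of the summands of level at least~$k$. Then $\kappa_{k+1}\le\kappa_k\le\norm K$. If $K$ is compact, then $\kappa_k\to0$, because a bounded sequence whose $k^{\text{th}}$ term lies in this span is weakly null.

Our first lemma says that, up to a $2$-summing error, an operator must respect the part of~$X$ which was attached at any given index.

\begin{lemma}\label{L:invariance}
Let $t\in\mathcal T_k$, and let $L\colon L_1(\Omega_t)\to X$ be an operator which vanishes on~$B_t$.
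\begin{enumerate}
\item\label{inv1} There is an operator $w\colon H_k\to W$ with $\pi_2(w)\lesssim\norm L$ such that $L|_{H_k}-jw$ takes values in $V+j(W_t)$.
\item\label{inv2} Suppose that $L|_{H_k}=v+\Psi$, where $v\colon H_k\to V$ and $\Psi\colon H_k\to X$. Let $\Lambda$ be an operator from~$V$ to a tame space such that $\Lambda u_t=0$. Then
\[ \pi_2(\Lambda v)\lesssim\norm\Lambda\bigl(\norm L+\pi_2(\Psi)\bigr). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\Phi(\omega)=L(\lvert\Omega_t\rvert1_{\{\omega\}})$, so that $\norm{\Phi(\omega)}\le\norm L$ and $\widehat\Phi f=Lf$. Choosing representatives pointwise, write $\Phi=F_1+jG_1+jG_0$. Here $F_1$ takes values in~$V$, $G_0$ takes values in~$W_t$, $G_1$ takes values in~$W$ and has no $W_t$-component, and all three functions are bounded by~$2\norm L$.

By~\eqref{Eq:relation}, $\widehat G_1b\in N$ for $b\in B_t$. Hence each coordinate of~$G_1$, viewed as a function on some $\Omega_t\times\Omega_{t'}$ with $t'\ne t$, belongs to $B_t^\perp\otimes\C^{\Omega_{t'}}+\C^{\Omega_t}\otimes S_{t'}$. Apply Proposition~\ref{P:random}\ref{random2} to each coordinate, and let $G$ be the function whose coordinates are the resulting first summands. The parts $G^{(l)}$ and $G_1^{(l)}$ of level~$l$ take values in an $L_1$-space, so Lemma~\ref{L:tame}\ref{tame1} gives
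\[ \norm{G^{(l)}}_{L_2(W)}\lesssim\norm{G^{(l)}}_{L_1(W)}\lesssim\norm{G_1^{(l)}}_{L_1(W)}\le\norm{G_1^{(l)}}_{L_2(W)}. \]
Adding the squares, we see that $G\in B_t^\perp\otimes W$ and $\norm G_{L_2(W)}\lesssim\norm L$. Moreover, $G_1-G$ takes values in~$N$. Setting $F=F_1+u(G_1-G)$, we obtain
\[ \Phi=F+jG+jG_0,\qquad\text{where}\quad\norm F_{L_2(V)}\lesssim\norm L. \]
By Lemma~\ref{L:tame}\ref{tame2}, the operator $w=\widehat G|_{H_k}$ satisfies~\ref{inv1}.

We turn to~\ref{inv2}, where we may suppose that $\norm\Lambda=1$. For $b\in B_t$, we have $\widehat Fb+j\widehat G_0b=0$, so $\widehat Fb\in u_t(N_t)$ by~\eqref{Eq:relation}. Thus $\Lambda\widehat F$ vanishes on~$B_t$, and Lemma~\ref{L:tame}\ref{tame2} shows that $\pi_2(\Lambda\widehat F)\lesssim\norm L$. Next, observe that
\begin{equation}\label{Eq:Lambda} \norm{\Lambda x}\lesssim\norm{x+jy}\qquad(x\in V,\ y\in W_t). \end{equation}
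Indeed, if $x+jy=x_1+jy_1$ with $x_1\in V$ and $y_1\in W$, then $y_1-y\in N$ and $x=x_1+u(y_1-y)$. Since $\Lambda u_t=0$, we get $\Lambda x=\Lambda x_1+\Lambda uy_2$, where $y_2$ is $y_1$ with its $W_t$-component removed. Hence $\norm{\Lambda x}\lesssim\norm{x_1}+\norm{y_1}$, which proves~\eqref{Eq:Lambda}.

For $h\in H_k$, we have $(v-\widehat F)h-j\widehat G_0h=(jw-\Psi)h$. Therefore \eqref{Eq:Lambda} gives
\[ \pi_2\bigl(\Lambda(v-\widehat F|_{H_k})\bigr)\lesssim\pi_2(jw-\Psi)\lesssim\norm L+\pi_2(\Psi), \]
and \ref{inv2} follows.
\end{proof}

We next associate partial traces with an operator on~$X$. Fix $k\in\N$ and $i\le n_k$, and let $\rho\colon V\to P_k$ be the contraction which maps $[h,p]_k$ to $h(i)p$ and vanishes on the other levels. For $t$ of level $k-1$ or~$k$, the operator $\rho u_t$ is the tensor product of a functional on~$S_t$ of norm $\lesssim1$ and a contraction $P_t\to P_k$. For all other~$t$, it is zero. Extending these functionals to $L_1(\Omega_t)$, we extend $\rho u$ to~$W$, and hence we extend $\rho$ to an operator $\rho_{k,i}\colon X\to P_k$ with $\norm{\rho_{k,i}}\lesssim1$. For $K\in\mathscr B(X)$, define
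\[ K_k\colon P_k\to P_k,\qquad K_kp=\frac1{n_k}\sum_{i=1}^{n_k}\rho_{k,i}K[e_i,p]_k. \]
The operator $K_k$ depends linearly on~$K$, satisfies $\norm{K_k}\lesssim\kappa_k$, and is compact if $K$ is.

\begin{lemma}\label{L:rigid}
Let $K\in\mathscr B(X)$, $k\in\N$ and $p\in P_k$. The operator
\[ H_k\to X,\qquad h\mapsto K[h,p]_k-[h,K_kp]_k, \]
has $2$-summing norm $\lesssim\kappa_k\norm p$.
\end{lemma}

\begin{proof}
Suppose that $\norm p=1$, and set $Th=K[h,p]_k$. For $U\in\mathcal U_k$, the operator $L_U\colon f\mapsto Kj(f\otimes p)$ on $L_1(\Omega_U)$ has norm at most~$\kappa_k$, vanishes on~$B_U$, and restricts to $TE_U$ on~$H_k$. Since $E_U+E_{-U}=I_{H_k}$, Lemma~\ref{L:invariance}\ref{inv1}, applied to $L_U$ and~$L_{-U}$, gives $w_U\colon H_k\to W$ such that $\pi_2(w_U)\lesssim\kappa_k$ and $T-jw_U$ takes values in $V+j(W_U+W_{-U})$.

Fix $U_1,U_2\in\mathcal U_k$ with $U_2\ne\pm U_1$. Let $w$ have the same components as $w_{U_2}$ in $W_{U_1}$ and~$W_{-U_1}$, and the same components as $w_{U_1}$ elsewhere. Then $\pi_2(w)\lesssim\kappa_k$. The natural map $X\to W/N$ has kernel~$V$, and every component of its composition with $T-jw$ is zero. Hence $T'=T-jw$ takes values in~$V$.

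Let $\mathscr B(H_k)$ act on~$V_k$ through the first tensor factor, and set $T''=\Pi_kT'$. The contraction $\Lambda_U=I_V-E_U\Pi_k$ annihilates the range of~$u_U$, so $\pi_2(\Lambda_UT'E_U)\lesssim\kappa_k$ by Lemma~\ref{L:invariance}\ref{inv2}. Furthermore,
\[ \Lambda_UT'E_U+\Lambda_{-U}T'E_{-U}=T'-\tfrac12T''-\tfrac12UT''U. \]
By~\eqref{Eq:Pauli}, applied in each coordinate of~$P_k$, the average of $UT''U$ over $\mathcal U_k$ is an operator of the form $T_0\colon h\mapsto[h,p_0]_k$. Consequently the operator
\[ T'-T_0=(I_V+\Pi_k)\bigl(T'-\tfrac12T''-\tfrac12T_0\bigr) \]
has $2$-summing norm $\lesssim\kappa_k$, and so does $T-T_0$. Finally,
\[ \norm{K_kp-p_0}\lesssim\frac1{n_k}\sum_{i=1}^{n_k}\norm{(T-T_0)e_i}\le n_k^{-1/2}\pi_2(T-T_0)\lesssim n_k^{-1/2}\kappa_k. \]
As $\pi_2(I_{H_k})=n_k^{1/2}$, we may replace $p_0$ with~$K_kp$.
\end{proof}

\begin{lemma}\label{L:edge}
Let $K\in\mathscr B(X)$, $\theta\in\Theta_k$ and $(p,p')\in\Gamma_\theta$. Then
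\[ \norm{\theta q_kK_kp-q_{k+1}K_{k+1}p'}\lesssim(1+\norm\theta)\,\kappa_kn_k^{-1/2}\max\{\norm p,\norm{p'}\}. \]
\end{lemma}

\begin{proof}
Suppose that $(p,p')$ has norm~$1$, and take a preimage $y\in P_\theta$ with $\norm y\le2$. The operator $L\colon f\mapsto Kj(f\otimes y)$ on $L_1(\Omega_\theta)$ has norm at most~$2\kappa_k$ and vanishes on~$B_\theta$. By Lemma~\ref{L:rigid}, $L|_{H_k}=v+\Psi$, where
\[ vh=[h,K_kp]_k+[h,K_{k+1}p']_{k+1}\qquad\text{and}\qquad\pi_2(\Psi)\lesssim\kappa_k. \]
Given a unit vector $x^*\in M_{k+1}^*$, define $\Lambda\colon V\to H_{k+1}$ by
\[ \Lambda[h,a]_k=x^*(\theta q_ka)h,\qquad\Lambda[h,a]_{k+1}=-x^*(q_{k+1}a)h, \]
and $\Lambda=0$ on the other levels. Then $\norm\Lambda\le1+\norm\theta$ and $\Lambda u_\theta=0$. The operator $\Lambda v$ is the inclusion $H_k\to H_{k+1}$, whose $2$-summing norm is~$n_k^{1/2}$, multiplied by $x^*(\theta q_kK_kp-q_{k+1}K_{k+1}p')$. The conclusion therefore follows from Lemma~\ref{L:invariance}\ref{inv2}.
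\end{proof}

We are now in a position to pass to the limit.

\begin{lemma}\label{L:symbol}
There is an operator $\chi\colon\mathscr K(X)\to\mathscr D$ with the following properties:
\begin{enumerate}
\item\label{sym1} $\norm{q_kK_k-\chi(K)^{(k)}q_k}\lesssim\delta_k\norm K$ for $K\in\mathscr K(X)$ and $k\in\N$;
\item\label{sym2} if $A\in\mathscr B(M)$ and $q_kK_k=A^{(k)}q_k$ for every $k\in\N$, then $\chi(K)=A$;
\item\label{sym3} $\chi$ vanishes on $\mathscr A(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix maps $s_k\colon M\to P_k$, not necessarily linear, such that $q_ks_k(x)=J_1x$ and $\norm{s_k(x)}\le2\norm{J_1x}$. Let $K$ be compact with $\norm K\le1$, and define
\[ \alpha_k(x)=Q_1q_kK_ks_k(x)\qquad(x\in M). \]
For $p\in P_k$ and $i\le d_k$, apply Lemma~\ref{L:edge} with $\theta=J_1Q_i$ and $p'=s_{k+1}(Q_iq_kp)$. Here $\norm\theta\le D_k^2$ and $\norm{p'}\le2D_k^2\norm p$. After composing with~$Q_1$, we obtain
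\begin{equation}\label{Eq:step} \norm{Q_iq_kK_kp-\alpha_{k+1}(Q_iq_kp)}\lesssim D_k^5n_k^{-1/2}\norm p=D_k^{-4}\delta_k\norm p. \end{equation}
The choice $i=1$ and $p=s_k(x)$ gives $\norm{\alpha_k(x)-\alpha_{k+1}(x)}\lesssim D_k^{-3}\delta_k\norm x$. Hence $(\alpha_k)$ converges uniformly on bounded sets to a map $A\colon M\to M$, and $\norm{\alpha_{k+1}(x)-A(x)}\lesssim D_k^{-3}\delta_k\norm x$. Substituting this in~\eqref{Eq:step}, we find that
\begin{equation}\label{Eq:limit} \norm{Q_iq_kK_kp-A(Q_iq_kp)}\lesssim D_k^{-2}\delta_k\norm p. \end{equation}

Taking $i=1$ and $p=s_k(x)+\lambda s_k(y)$ and letting $k\to\infty$, we see that $A(x+\lambda y)=A(x)+\lambda A(y)$. Each $\alpha_k$ maps the unit ball into a compact set, so $A\in\mathscr K(M)$. Applying $J_i$ in~\eqref{Eq:limit} and summing over~$i$ gives $\norm{q_kK_k-A^{(k)}q_k}\lesssim\delta_k$. It follows that
\[ \norm A_k\le2\norm{A^{(k)}q_k}\lesssim\kappa_k+\delta_k, \]
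so $A\in\mathscr D$ and $\norm A_{\mathscr D}\lesssim1$. Since $\alpha_k$ depends linearly on~$K$, the formula $\chi(K)=\lim_k\alpha_k$ defines an operator which satisfies~\ref{sym1}.

Under the hypothesis of~\ref{sym2}, we have $\alpha_k=A$ for every~$k$. To prove~\ref{sym3}, it suffices to consider a rank-one operator $K=x^*(\,\cdot\,)x$. Since $\sum_i\lvert x^*([e_i,p]_k)\rvert\le n_k^{1/2}\norm{x^*}\,\norm p$, we have $\norm{K_k}\lesssim n_k^{-1/2}\norm K$. Therefore $\norm{\alpha_k(y)}\lesssim D_k^2n_k^{-1/2}\norm K\,\norm y\to0$ for each $y\in M$.
\end{proof}

\begin{lemma}\label{L:onto}
For each $A\in\mathscr D$, there is an operator $T_A\in\mathscr K(X)$ such that
\[ \chi(T_A)=A\qquad\text{and}\qquad\chi(T_AT_B)=AB\qquad(A,B\in\mathscr D). \]
\end{lemma}

\begin{proof}
Lemma~\ref{L:lift} provides $\widetilde A_k\in\mathscr K(P_k)$ with $q_k\widetilde A_k=A^{(k)}q_k$ and $\norm{\widetilde A_k}\lesssim\norm A_k$. For $t\in\mathcal U_k$, set $\widetilde A_t=\widetilde A_k$. For $t=\theta\in\Theta_k$, we have $\theta A^{(k)}=A^{(k+1)}\theta$, so the compact operator $\widetilde A_k\oplus\widetilde A_{k+1}$ leaves $\Gamma_t$ invariant. A second application of Lemma~\ref{L:lift} gives $\widetilde A_t\in\mathscr K(P_t)$ such that
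\[ \partial_t\widetilde A_t=\widetilde A_k\partial_t,\qquad\partial_t'\widetilde A_t=\widetilde A_{k+1}\partial_t'\qquad\text{and}\qquad\norm{\widetilde A_t}\lesssim\norm A_k+\norm A_{k+1}. \]

Consider the operator on $V\oplus_1W$ which acts as $I\otimes\widetilde A_k$ on~$V_k$ and as $I\otimes\widetilde A_t$ on~$W_t$. It is compact, because these blocks are compact, each level contains finitely many of them, and their norms tend to~$0$. It leaves $N$ invariant and commutes with~$u$, so it induces a compact operator $T_A$ on~$X$. We have
\[ T_A[h,p]_k=[h,\widetilde A_kp]_k\qquad\text{and}\qquad T_AT_B[h,p]_k=[h,\widetilde A_k\widetilde B_kp]_k. \]
Hence $(T_A)_k=\widetilde A_k$ and $(T_AT_B)_k=\widetilde A_k\widetilde B_k$, and Lemma~\ref{L:symbol}\ref{sym2} completes the proof.
\end{proof}

It remains to identify the kernel of~$\chi$. We do so by cutting an operator off between two consecutive levels.

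\begin{lemma}\label{L:kernel}
Let $K\in\mathscr K(X)$ with $\chi(K)=0$. Then $K$ is approximable.
\end{lemma}

\begin{proof}
Suppose that $\norm K\le1$. Take an odd number~$k$, and set $\varepsilon=\kappa_k+2^{-k}$. We shall find $K'\in\mathscr A(X)$ with $\norm{K-K'}\lesssim\varepsilon$; this suffices because $\kappa_k\to0$. Lemma~\ref{L:edge}, with $\theta$ the identity and $p'=p$, together with Lemma~\ref{L:symbol}\ref{sym1} and~\eqref{Eq:nk}, shows that
\begin{equation}\label{Eq:small} \norm{q_kK_k}\lesssim\kappa_kn_k^{-1/2}+\delta_{k+1}\le\varepsilon n_k^{-1/2}. \end{equation}

Fix $t\in\Theta_k$. For each member~$y$ of the unit vector basis of~$P_t$, define
\[ \Upsilon_y\colon S_t\to X,\qquad\Upsilon_y(h+b)=K[h,\partial_ty]_k\qquad(h\in H_k,\ b\in B_t). \]
We claim that $\Upsilon_y$ extends to an operator $L_y\colon L_1(\Omega_t)\to X$ with $\norm{L_y}\lesssim\varepsilon$. By~\eqref{Eq:small}, we can write $K_k\partial_ty=a+a'$, where
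\[ q_ka=0,\qquad\norm a\lesssim\varepsilon\qquad\text{and}\qquad\norm{a'}\lesssim\varepsilon n_k^{-1/2}. \]
The pair $(a,0)$ belongs to~$\Gamma_t$, so it has a preimage $y'\in P_t$ with $\norm{y'}\lesssim\varepsilon$. Then the operator $f\mapsto j(f\otimes y')$ extends the map $h+b\mapsto[h,a]_k$. The rest of~$\Upsilon_y$ is
\[ h+b\mapsto\bigl(K[h,\partial_ty]_k-[h,K_k\partial_ty]_k\bigr)+[h,a']_k. \]
By Lemma~\ref{L:rigid} and Proposition~\ref{P:random}\ref{random1}, it has $2$-summing norm $\lesssim\varepsilon$ on $(S_t,\norm\cdot_1)$. Hence it also has an extension of norm $\lesssim\varepsilon$, which proves the claim.

We can arrange that the operators $L_y$ form a relatively compact set. Indeed, the operators $\Upsilon_y$ do so, because $K$ is compact and $S_t$ is finite-dimensional. Fix a projection~$O_t$ of $L_1(\Omega_t)$ onto~$S_t$, and choose a finite $\varepsilon/\norm{O_t}$-net $\Upsilon_{y_1},\dots,\Upsilon_{y_m}$ among them. For each~$y$, take a nearest net point~$\Upsilon_{y_i}$, and use the extension $L_{y_i}+(\Upsilon_y-\Upsilon_{y_i})O_t$. With this choice, the formula $G_t(f\otimes y)=L_yf$ defines a compact operator $G_t\colon W_t\to X$ such that
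\begin{equation}\label{Eq:Gt} \norm{G_t}\lesssim\varepsilon\qquad\text{and}\qquad G_t|_{N_t}=K\Pi_ku_t. \end{equation}

Now define a compact operator $G\colon V\oplus_1W\to X$ by:
\begin{itemize}
\item $G=K\varpi$ on the summands of level less than~$k$, on~$V_k$, and on $W_t$ for $t\in\mathcal U_k$;
\item $G=G_t$ on $W_t$ for $t\in\Theta_k$;
\item $G=0$ on the summands of level greater than~$k$.
\end{itemize}
The spaces $W_t$ for $t\in\Theta_k$ form an $\ell_1$-sum, so $\norm{K\varpi-G}\lesssim\varepsilon$. Moreover, $G(u_ts,-s)=0$ for all $t\in\mathcal T$ and $s\in N_t$. For $t\in\Theta_k$, this follows from~\eqref{Eq:Gt}. For every other~$t$, the vectors $s$ and $u_ts$ both lie in the first group of summands, or both lie in the third. Hence $G=K'\varpi$ for some $K'\in\mathscr K(X)$, and $\norm{K-K'}\lesssim\varepsilon$.

Let $V'$, $W'$ and~$N'$ be the parts of $V$, $W$ and~$N$ of level at most~$k$, and let $u'=(\Pi_1+\dots+\Pi_k)u|_{N'}$. The coordinate projection onto $V'\oplus_1W'$ induces a surjection of~$X$ onto
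\[ X'=(V'\oplus_1W')/\{(u's,-s):s\in N'\}, \]
and $K'$ is the composition of this surjection with a compact operator on~$X'$. Only finitely many indices~$t$ are involved in~$W'$. If $Z_t$ is a complement of $S_t$ in $L_1(\Omega_t)$, then $X'$ is isomorphic to the finite direct sum $V'\oplus\bigoplus_t(Z_t\otimes P_t)$, and thus to an $\ell_1$-space. By Lemma~\ref{L:lift}, $K'$ is approximable.
\end{proof}

\begin{proof}[Proof of Theorem~{\normalfont\ref{Thm:norms}}]
By Lemmas \ref{L:symbol}--\ref{L:kernel}, $\chi$ induces a bounded linear bijection of~$\mathfrak A_X$ onto~$\mathscr D$. Its inverse $A\mapsto T_A+\mathscr A(X)$ is multiplicative by Lemma~\ref{L:onto} and bounded by the open mapping theorem.

If $M$ is separable, then so are all the spaces $P_k$ and~$P_t$, and hence~$X$. If $M$ is finite-dimensional, then $V$ and~$W$ are $\ell_2$-sums of finite-dimensional spaces, so $X$ is reflexive.
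\end{proof}

\section{The proof of Theorem~\ref{Thm:main}}\label{S:5}

\noindent
We must express $\mathscr R$ in the form~\eqref{Eq:D}. Following Rota and Strang~\cite{RS}, we obtain the norms by taking suprema over bounded semigroups. Radicality enters only through the next lemma.

\begin{lemma}\label{L:semigroup}
Let $\mathscr R$ be a closed, radical subalgebra of $\mathscr K(M)$, and let $\mathcal F\subseteq\mathscr R$ be finite. Then the multiplicative semigroup generated by $\mathcal F$, the closed unit ball of~$\mathscr R$ and~$I_M$ is bounded.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the union of $\{I_M\}$ and the closed unit ball of~$\mathscr R$; this is a semigroup. Factor each $a\in\mathcal F$ as in~\ref{K2}, and let $Y$ be the direct sum of the intermediate spaces. We obtain compact operators $\alpha_a\colon M\to Y$ and $\beta_a\colon Y\to M$ such that $\beta_a\alpha_a=a$, and $\beta_{a'}\alpha_a=0$ for $a'\ne a$. By~\ref{K1}, the set
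\[ \Sigma=\{\alpha_ab\beta_{a'}:a,a'\in\mathcal F,\ b\in\mathcal B\} \]
is relatively compact in $\mathscr K(Y)$. A product of its members has the form $\alpha_ac\beta_{a'}$ with $c\in\mathscr R\cup\{I_M\}$. It has the same spectral radius as $c\beta_{a'}\alpha_a\in\mathscr R$, namely~$0$. By~\ref{K3}, these products form a bounded set.

Each element of our semigroup outside $\mathcal B$ can be written as
\[ b_0a_1b_1\cdots a_mb_m=b_0\beta_{a_1}(\alpha_{a_1}b_1\beta_{a_2})\cdots(\alpha_{a_{m-1}}b_{m-1}\beta_{a_m})\alpha_{a_m}b_m, \]
where $a_i\in\mathcal F$ and $b_i\in\mathcal B$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~{\normalfont\ref{Thm:main}}]
We first reduce to case~\ref{main3}. In case~\ref{main1}, let $M=\C1\oplus_1\mathscr R$ be the unitization. Left multiplication embeds $\mathscr R$ isometrically in $\mathscr K(M)$. Its image consists of the operators~$A$ such that $A1\in\mathscr R$ and $Ax=(A1)x$ for all $x\in M$, so it is $\tau$-closed. In case~\ref{main2}, we may replace $M$ with a separable, closed subspace which contains the ranges of all members of~$\mathscr R$ and on which their norms are unchanged. Then $\mathscr R$ is relatively $\tau$-closed by~\ref{K4} and the Hahn--Banach theorem.

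Suppose now that \ref{main3} holds. Each $A\in\mathscr K(M)\setminus\mathscr R$ is separated from~$\mathscr R$ by a $\tau$-continuous functional. As $M$ is separable, bounded sets of operators are separable and metrizable in the topology~$\tau$, so $\mathscr K(M)\setminus\mathscr R$ is Lindel\"of. Hence countably many functionals suffice. We list them as a sequence $(\phi_k)$, normalized so that $\norm{\phi_k}\le1$ on $\mathscr B(M)$, in which each of them occurs infinitely often. Thus
\begin{equation}\label{Eq:annihilator} \mathscr R=\{A\in\mathscr K(M):\phi_k(A)=0\ \text{for every}\ k\in\N\}. \end{equation}

Let $(a_i)$ be a dense sequence in~$\mathscr R$, and fix $k\in\N$. Let $\mathcal W_k$ be the semigroup of Lemma~\ref{L:semigroup} for $\mathcal F=\{ka_1,\dots,ka_k\}$, and let $C_k\ge1$ bound it. By~\ref{K4}, there are $d_k\in\N$, $\xi=(\xi_i)\in M^{d_k}$ and $\xi_1^*,\dots,\xi_{d_k}^*\in M^*$ such that the functional $\psi_k(A)=\sum_{i=1}^{d_k}\xi_i^*(A\xi_i)$ satisfies $\norm{\phi_k-\psi_k}\le1/(kC_k)$. Choose $\eta>0$ with $\eta C_k\max_i\norm{\xi_i}\le1$, and let $M_k$ be $M^{d_k}$ with the equivalent norm
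\[ \norm{(x_i)}_{M_k}=\sup_{w\in\mathcal W_k}\biggl(\Bigl\lvert\sum_{i=1}^{d_k}\xi_i^*(wx_i)\Bigr\rvert+\eta\max_i\norm{wx_i}\biggr). \]
We claim that the corresponding algebra~\eqref{Eq:D} is~$\mathscr R$.

Every member of $\mathcal W_k$ acts contractively on~$M_k$. Hence $\norm a_k\le\norm a$ for $a\in\mathscr R$, and $\norm{a_i}_k\le1/k$ for $i\le k$. It follows that $\mathscr R\subseteq\mathscr D$, and that this inclusion is contractive.

Conversely, $\mathcal W_k\subseteq\mathscr R\cup\{I_M\}$, so $\lvert\psi_k(w)\rvert\le\lvert\phi_k(w)\rvert+1\le2$ for $w\in\mathcal W_k$. Therefore $\norm\xi_{M_k}\le3$. For $A\in\mathscr D$, this implies that
\[ \lvert\phi_k(A)\rvert\le\lvert\psi_k(A)\rvert+\frac{\norm A}k\le\norm{A^{(k)}\xi}_{M_k}+\frac{\norm A}k\le3\norm A_k+\frac{\norm A}k\to0\qquad(k\to\infty). \]
Since each functional occurs infinitely often, \eqref{Eq:annihilator} shows that $A\in\mathscr R$. Thus $\mathscr D=\mathscr R$, with equivalent norms by the open mapping theorem, and Theorem~\ref{Thm:norms} supplies the space~$X$.
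\end{proof}

\begin{proof}[Proof of Corollary~{\normalfont\ref{C:iff}}]
Removing finitely many Riesz spectral subspaces from a compact operator is a finite-rank perturbation, and it makes the spectral radius as small as we wish. Hence $\mathfrak A_X$ is radical for every~$X$.

A finite-dimensional algebra is radical precisely when it is nilpotent, and then it satisfies Theorem~\ref{Thm:main}\ref{main1}. The space~$M$ in the preceding proof is finite-dimensional in this case, so $X$ is reflexive. This proves~\ref{iff1}.

In~\ref{iff2}, sufficiency is again Theorem~\ref{Thm:main}\ref{main1}. Conversely, suppose that $\mathscr R$ is isomorphic to~$\mathfrak A_X$. By~\ref{K1}, the map $x\mapsto axb=abx$ is compact on~$\mathscr R$ for all $a,b\in\mathscr R$. The elements whose multiplication operators are compact form a closed subspace. It contains all products, so it is equal to~$\mathscr R$.
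\end{proof}

\begin{remark}\label{R:justification}
We finish by verifying the examples in Remark~\ref{R:examples}.
\begin{itemize}
\item For~\ref{ex1}, apply Corollary~\ref{C:iff}\ref{iff1} to $z\C[z]/z^{n+1}\C[z]$. This algebra has dimension~$n$, index of nilpotency $n+1$, and exactly $n+1$ ideals. Every non-zero closed ideal of $\mathscr K(X)$ contains $\mathscr A(X)$, so $\mathscr K(X)$ has $n+2$ closed ideals.
\item For~\ref{ex2}, let $Y$ be a Banach space. Apply Theorem~\ref{Thm:norms} to $M=\C\oplus Y$, with $d_k=1$ and $\norm{(\lambda,y)}_{M_k}=k\lvert\lambda\rvert+\norm y$. Then $\norm A_k\to0$ if and only if $A(\lambda,y)=(0,\lambda y_0)$ for some $y_0\in Y$. Hence $\mathscr D$ is $Y$ with the zero product.
\item Both algebras in~\ref{ex3} are separable and radical, so it suffices to check that each is generated by an element whose multiplication operator is compact. For $L_1[0,1]$, take the constant function~$1$, which acts as the Volterra integration operator. For $\ell_1(\N,e^{-n^2})$, take the point mass at~$1$, which acts as a weighted shift with weights $e^{-2n-1}\to0$.
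\end{itemize}
\end{remark}

\begin{thebibliography}{99}

\bibitem{A} F.~E.~Alexander, \emph{Compact and finite rank operators on subspaces of $\ell_p$}, Bull. London Math. Soc. \textbf{6} (1974), 341--342.

\bibitem{AH} S.~A.~Argyros and R.~G.~Haydon, \emph{A hereditarily indecomposable $\mathscr L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. \textbf{206} (2011), 1--54.

\bibitem{Ba} G.~F.~Bachelis, \emph{A factorization theorem for compact operators}, Illinois J. Math. \textbf{20} (1976), 626--629.

\bibitem{Br} S.~Brenner, \emph{Endomorphism algebras of vector spaces with distinguished sets of subspaces}, J. Algebra \textbf{6} (1967), 100--114.

\bibitem{DS} K.~R.~Davidson and S.~J.~Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the geometry of Banach spaces, Vol.~I, North-Holland, 2001, 317--366.

\bibitem{D} A.~M.~Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

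\bibitem{DJT} J.~Diestel, H.~Jarchow and A.~Tonge, \emph{Absolutely summing operators}, Cambridge University Press, 1995.

\bibitem{DHLV} I.~Dinur, M.-H.~Hsieh, T.-C.~Lin and T.~Vidick, \emph{Good quantum LDPC codes with linear time decoders}, arXiv:2206.07750.

\bibitem{E} P.~Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{FS} M.~Feder and P.~Saphar, \emph{Spaces of compact operators and their dual spaces}, Israel J. Math. \textbf{21} (1975), 38--49.

\bibitem{F} T.~Figiel, \emph{Factorization of compact operators and applications to the approximation problem}, Studia Math. \textbf{45} (1973), 191--210.

\bibitem{KP} G.~Kalachev and P.~Panteleev, \emph{Two-sided robustly testable codes}, arXiv:2206.09973.

\bibitem{K} B.~S.~Kashin, \emph{The widths of certain finite-dimensional sets and classes of smooth functions}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977), 334--351.

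\bibitem{LW} N.~J.~Laustsen and H.~Wirzenius, \emph{Compactness of compositions of strictly singular operators on direct sums of Baernstein, Schreier and $\ell_p$-spaces}, Proc. Amer. Math. Soc., to appear.

\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach spaces~I}, Springer, 1977.

\bibitem{LS} R.~Liu and J.~Shen, \emph{Duals of separable Banach spaces as Calkin algebras and universal ideal quotients}, arXiv:2609.32334.

\bibitem{M} P.~Motakis, \emph{Separable spaces of continuous functions as Calkin algebras}, J. Amer. Math. Soc. \textbf{37} (2024), 1--37.

\bibitem{P1} G.~Pisier, \emph{Counterexamples to a conjecture of Grothendieck}, Acta Math. \textbf{151} (1983), 181--208.

\bibitem{P2} G.~Pisier, \emph{Factorization of linear operators and geometry of Banach spaces}, CBMS Regional Conf. Ser. in Math.~60, Amer. Math. Soc., 1986.

\bibitem{RS} G.-C.~Rota and G.~Strang, \emph{A note on the joint spectral radius}, Indag. Math. \textbf{22} (1960), 379--381.

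\bibitem{ST} V.~S.~Shulman and Yu.~V.~Turovskii, \emph{Joint spectral radius, operator semigroups, and a problem of W.~Wojty\'nski}, J. Funct. Anal. \textbf{177} (2000), 383--441.

\bibitem{T} M.~Tarbard, \emph{Hereditarily indecomposable, separable $\mathscr L_\infty$ Banach spaces with $\ell_1$ dual having few but not very few operators}, J. London Math. Soc. (2) \textbf{85} (2012), 737--764.

\bibitem{TW1} H.-O.~Tylli and H.~Wirzenius, \emph{The quotient algebra of compact-by-approximable operators on Banach spaces failing the approximation property}, J. Aust. Math. Soc. \textbf{110} (2021), 266--288.

\bibitem{TW2} H.-O.~Tylli and H.~Wirzenius, \emph{Closed ideals in the algebra of compact-by-approximable operators}, J. Funct. Anal. \textbf{282} (2022), 109328.

\bibitem{V} K.~Vala, \emph{On compact sets of compact operators}, Ann. Acad. Sci. Fenn. Ser. A~I \textbf{351} (1964).

\end{thebibliography}

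\end{document}
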